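\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}
\title{The merging exponent and\\ quasisymmetrically minimal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Cover a bounded set $E\subseteq\R$ by intervals and let them grow: at each step every interval is doubled, and overlapping intervals merge. The merging exponent $\tau(E)$ measures how many intervals are needed if the growth is to remain bounded. We show that no quasisymmetric homeomorphism of the line maps $E$ to a set of dimension less than one if and only if $\tau(E)=\infty$. Quantitatively, the least dimension that can be reached with doubling constant $C$ equals $\tau(E)/(\tau(E)+\log_2 C)$ up to an absolute factor. We deduce that a uniformly perfect $E$ is minimal for self-maps of the line exactly when it has conformal dimension one. These results hold for both the Hausdorff and the packing dimension.
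\end{abstract}

\section{Introduction}
The dimension of a set is preserved by bi-Lipschitz maps, while general homeomorphisms can change it almost at will. Quasisymmetric maps lie between these two classes. On the real line, they may be described as follows. Write $|I|$ for the length of an interval $I$, and $\lambda I$ for the concentric interval of length $\lambda|I|$. Call an increasing homeomorphism $g\colon\R\to\R$ \emph{$C$-doubling} if
\begin{equation}\label{eq:doubling}
|g(2I)|\le C\,|g(I)|\qquad\text{for all bounded intervals }I.
\end{equation}
Equivalently, the measure $\mu(A)=|g(A)|$ is doubling with constant $C$. Up to a reflection, the quasisymmetric homeomorphisms of $\R$ are the maps that satisfy \eqref{eq:doubling} for some $C\ge2$.

A set $E\subseteq\R$ is called \emph{quasisymmetrically minimal} if $\dim_H g(E)=1$ for all such $g$. By a theorem of Kovalev \cite{Kov}, every other set has images of arbitrarily small dimension. Minimality is not a matter of size. Tukia \cite{Tukia} found sets of full measure in $[0,1]$ that are not minimal. On the other hand, Hakobyan \cite{Hak06} showed that all middle interval Cantor sets of dimension one are minimal, including those of length zero. Further minimal sets are the quasisymmetrically thick sets of \cite{SW,BHM}, the uniform Cantor sets of dimension one \cite{HW,WW}, and several classes of homogeneous perfect sets \cite{Xiao,XZ}; for the packing dimension see \cite{WW,LLY}. All these results concern sets with a prescribed hierarchical structure. To our knowledge, the problem of characterizing the minimal sets has remained open.

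There is a second notion of minimality. The \emph{conformal dimension} of $E$ is the infimum of $\dim_H f(E)$ over all quasisymmetric embeddings $f$ of $E$ into arbitrary metric spaces. Lower bounds for it have required separate proofs. Answering a question of Bishop and Tyson \cite{BT}, Hakobyan \cite{Hak10} constructed sets of length zero and conformal dimension one. Binder, Hakobyan and Li \cite{BHL} gave more general sufficient conditions, and used them to determine the conformal dimension of the Brownian graph. Beyond such classes of examples, it does not seem to have been known when the two notions agree.

We settle both questions for bounded sets. We attach to $E$ a number $\tau(E)\in[0,\infty]$, the \emph{merging exponent}, whose definition involves neither maps nor measures. It only counts intervals and applications of the predecessor operation of Flesch, Predtetchinski and Suomala \cite{FPS}, which doubles every component of an open set. The main result (Theorem \ref{thm:main}) is the estimate
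\begin{equation}\label{eq:intro}
\frac{\tau(E)}{\tau(E)+\log_2C}\;\le\;\inf_{g\ C\text{-doubling}}\dim_H g(E)\;\le\;103\,\frac{\tau(E)}{\tau(E)+\log_2C}\,,
\end{equation}
valid for every bounded $E$ and every $C\ge2$. In particular, $E$ is minimal if and only if $\tau(E)=\infty$. We then show that for uniformly perfect sets the same condition characterizes conformal dimension one (Corollary \ref{cor:conformal}), and that uniform perfectness cannot be omitted (Example \ref{exl:notUP}).

Section \ref{sec:exponent} contains the definition of the merging exponent and the lower bound in \eqref{eq:intro}. The upper bound is proved in Section \ref{sec:main}. Section \ref{sec:maps} deals with maps into metric spaces. In Section \ref{sec:remarks} we consider unions of compact sets and porous sets, and pose a problem.

\section{The merging exponent}\label{sec:exponent}
\subsection{Main definitions}
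From now on, $E$ is a non-empty bounded subset of $\R$, and logarithms are to base $2$. Following \cite{FPS}, the \emph{predecessor} of an open set $U\subseteq\R$ is
\[U_*=\bigcup\{2I: I\subseteq U\text{ is a bounded open interval}\}.\]
Since $I\subseteq J$ implies $2I\subseteq 2J$, the predecessor of a bounded open set is the union of the doubles of its components. The operation is monotone. It also commutes with increasing unions, because $2I$ is the union of the sets $2I'$ over the open intervals $I'$ with closure in $I$.

A \emph{simple set} is a finite, possibly empty, union of bounded open intervals. Let $U_1,U_2,\dots$ be simple sets. For $N\ge1$ put
\begin{equation}\label{eq:growth}
W^N_k=\emptyset\quad(k>N),\qquad W^N_k=(W^N_{k+1})_*\cup U_k\quad(k=N,\dots,1).
\end{equation}
In words: start from $U_N$, double its components, add $U_{N-1}$, double again, and continue until $U_1$ has been added. We say that the sequence $(U_k)$ is \emph{confined} if $\bigcup_N W_1^N$ is bounded. It has \emph{order} $t$ if each $U_k$ is a union of at most $2^{tk}$ open intervals.

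The \emph{merging exponent} $\tau_H(E)$ is the infimum of those $t>0$ for which there is a confined sequence of order $t$ such that each point of $E$ lies in infinitely many $U_k$. Replacing ``infinitely many'' by ``all but finitely many'' defines $\tau_P(E)$. Here $\inf\emptyset=\infty$. Both exponents are monotone in $E$ and invariant under affine bijections, and $\tau_H\le\tau_P$.

A \emph{nest} is a sequence $W_1,W_2,\dots$ of bounded open sets with $(W_{k+1})_*\subseteq W_k$ for all $k$. A nest is decreasing, and for open intervals $I$,
\begin{equation}\label{eq:nest}
I\subseteq W_{k+j}\quad\Longrightarrow\quad 2^jI\subseteq W_k .
\end{equation}
In particular, an interval contained in $W_k$ has length at most $2^{1-k}\diam W_1$.

\begin{lemma}\label{lem:nest}
A sequence $(U_k)$ of simple sets is confined if and only if there is a nest with $U_k\subseteq W_k$ for all $k$.
\end{lemma}
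\begin{proof}
Given such a nest, downward induction on $k$ shows that $W_k^N\subseteq W_k$. Conversely, the sets $W_k^N$ increase with $N$, so the sets $W_k=\bigcup_NW_k^N$ satisfy $(W_{k+1})_*\cup U_k=W_k$. They are bounded if $(U_k)$ is confined.
\end{proof}

For instance, $\tau_H([0,1])=\infty$. Otherwise all the sets of some nest would contain $[0,1]$, contrary to \eqref{eq:nest}.

The two exponents correspond to the Hausdorff dimension $\dim_H$ and the packing dimension $\dim_P$. We treat them together: $(\dim,\tau)$ stands for either $(\dim_H,\tau_H)$ or $(\dim_P,\tau_P)$. A sequence of sets \emph{captures} $Z$ if each point of $Z$ lies in infinitely many of them in the first case, and in all but finitely many in the second. We will use the following standard description of the dimensions.

\begin{lemma}\label{lem:dim}
Let $Z$ be a metric space and $0<\rho<1$.
\begin{enumerate}
\item[(1)] If $\dim Z<s$, then $Z$ is captured by a sequence whose $k$th term is a union of at most $\rho^{-sk}$ sets of diameter at most $\rho^k$.
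\item[(2)] If $Z$ is captured by a sequence whose $k$th term is a union of at most $2^{tk}$ sets of diameter at most $c\rho^k$, then $\dim Z\le t/\log(1/\rho)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\dim_HZ<s'<s$. There are sets $A_i$ covering each point infinitely often, and positive numbers $r_i\ge\diam A_i$ with $\sum r_i^{s'}\le1$. Assign $A_i$ to the $k$th term if $\rho^{k+1}<r_i\le\rho^k$. This term receives at most $\rho^{-(k+1)s'}$ sets, which is at most $\rho^{-sk}$ for large $k$. Replace the finitely many other terms by the empty set.

If $\dim_PZ<s$, then $Z$ is an increasing union of sets $Z_j$ of upper box dimension less than $s$. For large $k$, let the $k$th term be an optimal cover of $Z_{j(k)}$ at scale $\rho^k$, where $j(k)\to\infty$ sufficiently slowly.

(2) For the Hausdorff dimension, note that $\sum_k2^{tk}\rho^{sk}<\infty$ when $s>t/\log(1/\rho)$. For the packing dimension, note that the intersection of all the terms from the $j$th on has upper box dimension at most $t/\log(1/\rho)$.
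\end{proof}

\subsection{A dimension defined using doubling measures}
For $C\ge2$, let
\[\Delta_C(E)=\inf\{\dim g(E): g\text{ is }C\text{-doubling}\}.\]
The identity is $2$-doubling. Hence Lemma \ref{lem:nest}, \eqref{eq:nest} and Lemma \ref{lem:dim}(2) give
\begin{equation}\label{eq:trivial}
\Delta_C(E)\le\dim E\le\min\{1,\tau(E)\}.
\end{equation}
In what follows, the fraction $\tau/(\tau+\log C)$ is read as $1$ when $\tau=\infty$.

\begin{prop}\label{prop:lower}
For every $C\ge2$ we have $\Delta_C(E)\ge\dfrac{\tau(E)}{\tau(E)+\log C}$.
\end{prop}
\begin{proof}
We may assume that $\Delta_C(E)<1$. Let $g$ be $C$-doubling with $\dim g(E)<s<1$, and let $\mu(A)=|g(A)|$. Summing \eqref{eq:doubling} over components, we get $\mu(U_*)\le C\mu(U)$ for every simple set $U$, as in \cite{FPS}.

Fix $\rho>0$ with $C\rho^{1-s}<1$. Apply Lemma \ref{lem:dim}(1) to $g(E)$, enclose each non-empty set of the $k$th term in an open interval of length $2\rho^k$, and take preimages under $g$. This gives a sequence $(U_k)$ of order $s\log(1/\rho)$ that captures $E$. All its intervals meet $E$, and $\mu(U_k)\le2\rho^{(1-s)k}$. By \eqref{eq:growth},
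\[\mu(W_1^N)\le\sum_{k\ge1}C^{k-1}\mu(U_k)<\infty,\]
with a bound independent of $N$. Every component of $W_1^N$ meets $E$. Thus the sets $g(W_1^N)$ lie within a fixed distance of $g(E)$, and $(U_k)$ is confined. Letting $\rho$ increase to $C^{-1/(1-s)}$, we obtain $\tau(E)\le\frac{s}{1-s}\log C$. Equivalently, $s\ge\tau(E)/(\tau(E)+\log C)$.
\end{proof}

\section{When can the dimension be lowered?}\label{sec:main}
To reverse Proposition \ref{prop:lower}, we have to turn a nest into a doubling measure. The technique of reducing a measure by a factor $\eps$ on each of several successive enlargements of a set is due to \cite{FPS}. There it is applied to finitely many simple sets, and the doubling constant must be taken large depending on these sets. We need a constant that is prescribed in advance and serves infinitely many sets. Moreover, the measure of $W_k$ itself cannot always be made small: an example in \cite[Section 3]{FPS} yields a nest in which every $W_k$ contains all but countably many points of $(0,1)$. We shall therefore control each interval inside $W_k$ separately.

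\subsection{Statement of the main result}

\begin{thm}\label{thm:main}
For every bounded set $E\subseteq\R$ and every $C\ge2$,
\[\frac{\tau(E)}{\tau(E)+\log C}\le\Delta_C(E)\le103\,\frac{\tau(E)}{\tau(E)+\log C}\,.\]
\end{thm}

\begin{rem}
\emph{(a)} No measurability or homogeneity of $E$ is assumed.

\smallskip\noindent\emph{(b)} If $\dim E=d<1$, the case $C=2$ and \eqref{eq:trivial} give $d\le\tau(E)\le d/(1-d)$. So the theorem contains Kovalev's theorem for bounded subsets of the line. When $d>0$, it also shows that $\Delta_C(E)$ decays at the exact rate $1/\log C$.

\smallskip\noindent\emph{(c)} The value $103$ is only what the proof happens to give.
\end{rem}

\begin{cor}\label{cor:minimal}
If $\tau(E)=\infty$, then $\dim g(E)=1$ for every quasisymmetric homeomorphism $g$ of $\R$. If $\tau(E)<\infty$, then $\dim g(E)$ can be made arbitrarily small. In particular, $E$ is quasisymmetrically minimal if and only if $\tau_H(E)=\infty$.
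\end{cor}

\subsection{The proof of Theorem \ref{thm:main}}
The lower bound is Proposition \ref{prop:lower}. For the upper bound we prove the following claim.

\medskip\noindent\textbf{Claim.} \emph{Let $(W_k)$ be a nest with $\diam W_1<1/3$, and let $0<\eps\le1/3$. There is an $\eps^{-17}$-doubling homeomorphism $g$ such that}
\begin{equation}\label{eq:claim}
|g(I)|\le\eps^{k/6-3}\qquad\text{\emph{for all $k$ and all open intervals} }I\subseteq W_k.
\end{equation}

In Part I we construct a sequence of partitions of $\R$, in which each interval is cut into three. The central pieces close in on points that do not lie deep in the nest. In Part II we give the three pieces the proportions $\eps$, $1-2\eps$, $\eps$ of the mass. For the usual triadic partitions this is a classical singular doubling measure, of the kind that goes back to Kahane \cite{Kahane}.

\bigskip\noindent\textsc{Part I: Constructing the partitions.}
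We define partitions $\mathcal P_0,\mathcal P_1,\dots$ of $\R$ into closed intervals with disjoint interiors. Each interval $J$ is declared either \emph{outer} or \emph{inner}, and it carries a \emph{mark} $z(J)\in J$. The mark of an outer interval is a point of its open middle third, which for the moment is arbitrary.

The partition $\mathcal P_0$ consists of the intervals $[i,i+1]$, $i\in\mathbb Z$, all of them outer. To pass from $\mathcal P_n$ to $\mathcal P_{n+1}$, cut each $J$ into three \emph{children}. The left and right children are outer. The central child is inner and inherits the mark $z(J)$. The cuts are placed as follows.
\begin{itemize}
\item If $J$ is outer, its children have lengths $\frac16|J|$, $\frac23|J|$, $\frac16|J|$.
\item If $J$ is inner, its central child is the image of $J$ under the homothety with centre $z(J)$ and ratio $\frac12$.
\end{itemize}
For any choice of the marks, the following hold.
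\begin{enumerate}
\item[(P1)] Each child of $J$ has length between $\frac18|J|$ and $\frac23|J|$.
\item[(P2)] The lengths of adjacent intervals of $\mathcal P_n$ differ by a factor of at most $12$.
\item[(P3)] If $B$ is an open interval with $|B|\le1$, then there are $n$ and adjacent $J,J'\in\mathcal P_n$ such that $B\subseteq J\cup J'$, and $B$ contains a child $J''$ of $J$ or of $J'$.
\end{enumerate}

Indeed, by induction, the mark of an inner interval $J$ is at distance at least $\frac14|J|$ from both endpoints. So every outer child occupies a proportion between $\frac18$ and $\frac38$ of its parent. This gives (P1), and it shows that the lengths of adjacent siblings differ by a factor of at most $4$.

Any two adjacent intervals of $\mathcal P_n$ arise from two adjacent siblings, or from two adjacent members of $\mathcal P_0$, by passing zero or more times to the outer children at the common endpoint. The first such step changes the ratio of the lengths by a factor of at most $3$. After it both intervals are outer, and the ratio no longer changes. This proves (P2).

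For (P3), take the largest $n$ such that $B$ lies in the union of two adjacent members of $\mathcal P_n$. It exists because $|B|\le1$ and the members of $\mathcal P_n$ have length at most $(2/3)^n$. Then $B$ meets the interiors of three consecutive members of $\mathcal P_{n+1}$, and it contains the middle one.

We now choose the marks. For $J\in\mathcal P_n$, let $J_0\supseteq\dots\supseteq J_n=J$ be its line of ancestors, and let $o(J)$ be the number of outer intervals among $J_1,\dots,J_n$. We arrange that
\begin{enumerate}
\item[(P4)] $z(J)\notin W_{6o(J)+1}$ for every $J$.
\end{enumerate}
For $J\in\mathcal P_0$ this is possible since $\diam W_1<1/3$. Suppose that $J$ satisfies (P4). Then so does its central child. Let $J'$ be an outer child of $J$, and let $M$ be the open middle third of $J'$. By (P1) we have $|M|\ge|J|/24$, so $2^6M\supseteq J\ni z(J)$. By \eqref{eq:nest}, $M$ is not contained in $W_{6o(J)+7}=W_{6o(J')+1}$. We let $z(J')$ be any point of $M$ outside this set.

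\bigskip\noindent\textsc{Part II: Constructing the measure.}
Give each member of $\mathcal P_0$ mass $1$. If $J$ has mass $\mu(J)$, give each outer child mass $\eps\mu(J)$, and the central child mass $(1-2\eps)\mu(J)\ge\eps\mu(J)$. The lengths and the masses of the members of $\mathcal P_n$ are positive and tend to zero uniformly. Hence there is an increasing homeomorphism $g$ of $\R$ with $|g(J)|=\mu(J)$ for all $J$. We write $\mu(A)=|g(A)|$.

The masses of adjacent siblings differ by a factor of at most $1/\eps$, and passing to the outer children at a common endpoint preserves the ratio. Therefore, for adjacent $J,J'\in\mathcal P_n$,
\begin{equation}\label{eq:adjacent}
\mu(J\cup J')\le(1+\eps^{-1})\min\{\mu(J),\mu(J')\}\le\eps^{-2}\min\{\mu(J),\mu(J')\}.
\end{equation}

We check that $g$ is $\eps^{-17}$-doubling. Let $I$ be an open interval, and suppose first that $|I|\le1/2$. Apply (P3) to $B=2I$. By (P1) and (P2), both $J$ and $J'$ have length at most $96|J''|\le192|I|$. Let $L\in\mathcal P_{n+15}$ be a descendant of $J$ or $J'$ that contains the centre of $I$. Since $192\,(2/3)^{15}<1/2$, we have $L\subseteq I$. Thus, by \eqref{eq:adjacent},
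\[\mu(I)\ge\mu(L)\ge\eps^{15}\min\{\mu(J),\mu(J')\}\ge\eps^{17}\mu(2I).\]
If $1/2<|I|<4$, then $I$ contains a member of $\mathcal P_4$, so $\mu(I)\ge\eps^4$, while $\mu(2I)\le10\le\eps^{-3}$. If $|I|\ge4$, then $\mu(2I)\le2|I|+2\le5(|I|-2)\le5\mu(I)$. This proves the doubling property. Note that (P4) has not been used so far.

Next let $I\subseteq W_k$ be an open interval, and apply (P3) to $B=I$. Then $z(J'')\in W_k$, so (P4) gives $k\le6o(J'')$. Hence $\mu(J'')\le\eps^{o(J'')}\le\eps^{k/6}$. The parent of $J''$ has mass at most $\eps^{-1}\mu(J'')$, and \eqref{eq:adjacent} yields \eqref{eq:claim}. The claim is proved.

To finish, by \eqref{eq:trivial} we may assume that $\tau=\tau(E)<\infty$. Let $t>\tau$. Take a confined sequence $(U_k)$ of order $t$ that captures $E$, and a nest with $U_k\subseteq W_k$. After an affine change of variable, which does not affect doubling constants, we have $\diam W_1<1/3$.

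If $C\ge3^{17}$, apply the claim with $\eps=C^{-1/17}$. The sets $g(U_k)$ capture $g(E)$, and Lemma \ref{lem:dim}(2) with $\rho=\eps^{1/6}$ gives $\dim g(E)\le102\,t/\log C$. If $2\le C<3^{17}$, then $\Delta_C(E)\le t\le102\,t/\log C$ by \eqref{eq:trivial}. Letting $t\downarrow\tau$, we obtain in both cases
\[\Delta_C(E)\le\min\Big\{1,\frac{102\,\tau}{\log C}\Big\}\le\frac{103\,\tau}{\tau+\log C}\,.\]
This completes the proof of Theorem \ref{thm:main}. \qed

\section{Quasisymmetric maps into metric spaces}\label{sec:maps}
Let $(Y,d)$ be a metric space. An embedding $f\colon E\to Y$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[d(f(x),f(y))\le\eta\Big(\frac{|x-y|}{|x-z|}\Big)\,d(f(x),f(z))\qquad(x,y,z\in E,\ x\ne z).\]
It is \emph{power quasisymmetric} if one can take $\eta(u)=H\max\{u^K,u^{1/K}\}$ with $H,K\ge1$. A set is \emph{uniformly perfect} if there is $c>0$ such that, for each of its points $x$ and each positive $r$ less than its diameter, it contains a point $y$ with $cr\le|x-y|\le r$. Every quasisymmetric embedding of a uniformly perfect set is power quasisymmetric (\cite{TV}; see \cite[Theorem 11.3]{Hei}). We compare the following conditions.
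\begin{enumerate}
\item[(Q1)] $\tau(E)<\infty$.
\item[(Q2)] For each $s>0$, some quasisymmetric homeomorphism $g$ of $\R$ has $\dim g(E)<s$.
\item[(Q3)] Some power quasisymmetric embedding $f$ of $E$ into a metric space has $\dim f(E)<1$.
\end{enumerate}
Corollary \ref{cor:minimal} shows that (Q1) implies (Q2). Since $\R$ is uniformly perfect, (Q2) implies (Q3).

To close the circle we need a substitute for the measure $|g(\cdot)|$. Suppose that $E$ has at least two points, and that $f$ is power quasisymmetric with constants $H,K$. Then $f(E)$ is bounded. For a bounded non-degenerate interval $I$, put
\[\psi(I)=\sup_{a,b\in E}\;d(f(a),f(b))\left(\frac{|I|}{\diam(I\cup\{a,b\})}\right)^{K}.\]

\begin{lemma}\label{lem:psi}
\begin{enumerate}
\item[(1)] If $I\subseteq J$, then $\psi(J)\le(|J|/|I|)^K\psi(I)$.
\item[(2)] If $x<y$ are points of $E$, then $\psi([x,y])\le2H\,d(f(x),f(y))$.
\item[(3)] If $\emptyset\ne A\subseteq E$, $r>0$ and $\diam f(A)\le r$, then $A$ lies in an open interval $I$ with $\psi(I)\le2\cdot3^KHr$.
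\item[(4)] If an interval $J$ is the union of bounded open intervals $I_1,\dots,I_m$, each meeting $E$, then $\psi(J)\le4^{K+1}H\sum_i\psi(I_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This holds because $\diam(J\cup\{a,b\})\ge\diam(I\cup\{a,b\})$.

(2) Let $a,b\in E$ and $u=\diam([x,y]\cup\{a,b\})/(y-x)\ge1$. Both $f(a)$ and $f(b)$ are within distance $Hu^Kd(f(x),f(y))$ of $f(x)$.

(3) If $A$ has more than one point, pick $x<y$ in $A$ with $y-x\ge\frac12\diam A$. Take an open interval $I\supseteq A$ of length $3(y-x)$, and use (1) and (2). If $A=\{x\}$, it suffices to see that $\psi((x-\sigma,x+\sigma))\to0$ as $\sigma\downarrow0$. Pairs $a,b$ within distance $\sqrt\sigma$ of $x$ contribute little to the supremum, since $f$ is continuous. The other pairs contribute at most $(2\sqrt\sigma)^K\diam f(E)$.

(4) If $|I_i|\ge|J|/4$ for some $i$, use (1). Otherwise, pass to a minimal subcover and number it from left to right, so that consecutive intervals intersect. Choose $x_i\in I_i\cap E$. Then $x_m-x_1\ge|J|/2$, and by (1) and (2),
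\[\psi(J)\le2^{K+1}H\,d(f(x_1),f(x_m))\le2^{K+1}H\sum_{i<m}d(f(x_i),f(x_{i+1})).\]
If $I$ is the longer of $I_i$ and $I_{i+1}$, then $\diam(I\cup\{x_i,x_{i+1}\})\le2|I|$. Hence $d(f(x_i),f(x_{i+1}))\le2^K(\psi(I_i)+\psi(I_{i+1}))$, and (4) follows.
\end{proof}

Before using the lemma, we show that the word ``power'' cannot be removed from (Q3).

\begin{exl}\label{exl:notUP}
There is a quasisymmetrically minimal compact set of conformal dimension zero.

Let $c_i=1-i^{-2}$ for $i\in\{2,4,8,\dots\}$, and let $c_i=1/(i+1)$ for the other $i\ge1$. Start from $[0,1]$, and at step $i$ remove the open middle part of proportion $c_i$ from each remaining interval. Call the resulting Cantor set $E$. Hakobyan \cite[Theorem 3.2 of the arXiv version]{Hak10} proved that if $\big(\prod_{i\le n}(1-c_i)\big)^{1/n}\to1$, then every power quasisymmetric image of such a set has Hausdorff dimension at least one. Here $\sum_{i\le n}\log\frac1{1-c_i}=O(\log^2n)$, so $E$ is minimal.

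Let $\ell_i$ be the length of the intervals left after step $i$. For $j\ge1$, call the intervals left after step $2^j$ the \emph{$j$-blocks}, and let $a_j$ be their length. The only $0$-block is $[0,1]$. With $i=2^j$, $j\ge1$, the distance between distinct $j$-blocks is at least
\begin{equation}\label{eq:separation}
\min_{n\le i}c_n\ell_{n-1}\ge\frac{\ell_{i-1}}{i+1}=\frac{2i^2}{i+1}\,\ell_i\ge2^ja_j .
\end{equation}
Let $p_j(x)$ be the left endpoint of the $j$-block containing $x\in E$. Put $\lambda_j=2^{1-4^j}$ and
\[f(x)=\sum_{j\ge0}\lambda_j\big(p_{j+1}(x)-p_j(x)\big).\]
For $x\neq y$, let $j=j(x,y)$ be the largest index such that $x$ and $y$ share a $j$-block. On this block, the function $f(x)-\lambda_jx=\sum_n(\lambda_n-\lambda_j)(p_{n+1}(x)-p_n(x))$ varies by at most $\lambda_ja_{j+1}$. Also $|x-y|\ge2a_{j+1}$ by \eqref{eq:separation}. Hence
\[\tfrac12\lambda_j|x-y|\le|f(x)-f(y)|\le\tfrac32\lambda_j|x-y|.\]

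Take distinct $x,y,z\in E$, and let $u=|x-y|/|x-z|$ and $m=j(x,z)$. If $j(x,y)\ge m$, then $|f(x)-f(y)|/|f(x)-f(z)|\le3u$. Otherwise this ratio is at most $3u/\lambda_m$, and \eqref{eq:separation} gives $u\ge2^m$. So the ratio is bounded by a finite non-decreasing function of $u$ that equals $3u$ for $u<2$. Thus $f$ is quasisymmetric. Finally, $f(E)$ is covered by $2^{2^j}$ sets of diameter at most $\frac32\lambda_j$, whence $\dim_Hf(E)=0$.
\end{exl}

\begin{thm}\label{thm:power}
For every bounded set $E\subseteq\R$, the conditions {\rm(Q1)}, {\rm(Q2)} and {\rm(Q3)} are equivalent.
\end{thm}
\begin{proof}
It remains to show that (Q3) implies (Q1). A singleton has $\tau=0$ by Proposition \ref{prop:lower}, so we may fix distinct points $a,b\in E$. Let $f$ be as in (Q3), with $\dim f(E)<s<1$. Put $\theta=2^{-K}d(f(a),f(b))$. By the definition of $\psi$, an interval $I$ that meets $E$ and has $|I|\ge\diam E$ satisfies $\psi(I)\ge\theta$.

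Let $D=2^K4^{K+1}H$, and fix $\rho>0$ with $D\rho^{1-s}<1$. By Lemma \ref{lem:dim}(1) and Lemma \ref{lem:psi}(3), there are families $\mathcal U_k$ of at most $\rho^{-sk}$ open intervals, all meeting $E$, whose unions $U_k$ capture $E$, and such that
\[S_k:=\sum_{I\in\mathcal U_k}\psi(I)\le2\cdot3^KH\rho^{(1-s)k}.\]
After replacing finitely many of the families by the empty one, we have $\sum_kD^kS_k<\theta$.

For a simple set $U$, let $\Psi(U)$ be the sum of $\psi$ over the components of $U$. All components of the sets $W_k^N$ in \eqref{eq:growth} meet $E$. So parts (1) and (4) of Lemma \ref{lem:psi} give
\[\Psi(W_k^N)\le D\big(\Psi(W_{k+1}^N)+S_k\big).\]
It follows that $\Psi(W_1^N)\le\sum_kD^kS_k<\theta$. Hence every component of $W_1^N$ is shorter than $\diam E$. Since it also meets $E$, the sequence $(U_k)$ is confined. Thus $\tau(E)\le s\log(1/\rho)<\infty$.
\end{proof}

\begin{cor}\label{cor:conformal}
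Let $E\subseteq\R$ be bounded and uniformly perfect. The infimum of $\dim f(E)$ over all quasisymmetric embeddings $f$ of $E$ into metric spaces equals the infimum over the quasisymmetric homeomorphisms of $\R$. The common value is $1$ if $\tau(E)=\infty$, and $0$ otherwise.
\end{cor}

\section{Further remarks}\label{sec:remarks}
We close with two applications of the merging exponent. The first concerns unions of compact sets, and the second the sharp rate at which porous sets can be compressed.

\subsection{Compact sets and their unions}
Tukia \cite{Tukia} showed that $[0,1]$ is the union of a set of Hausdorff dimension less than one and a set that has a quasisymmetric image of Hausdorff dimension less than one. So the union of two non-minimal sets may be minimal. We show that this cannot happen for compact sets. The reason is that for them $\tau_H$ is determined by finite covers.

A \emph{scheme} of order $t$ is a finite family of non-degenerate compact intervals with labels $k\ge1$, at most $2^{tk}$ of which have label $k$. It generates sets $F_1\supseteq F_2\supseteq\cdots$ as in \eqref{eq:growth}: the set $F_k$ is empty beyond the largest label, and otherwise it is the union of the intervals with label $k$ and the doubles of the components of $F_{k+1}$. Call a compact set $A$ \emph{$t$-sparse} if, for all $N$ and all $\delta>0$, there is a scheme of order $t$ such that
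\begin{itemize}
\item all labels exceed $N$,
\item all intervals meet $A$, and their interiors cover $A$,
\item all components of $F_1$ are shorter than $\delta$.
\end{itemize}

\begin{prop}\label{prop:union}
If $A$ is compact, then $\tau_H(A)=\inf\{t>0:A\text{ is $t$-sparse}\}$. If a bounded set $E$ is the union of compact sets $A_1,A_2,\dots$, then $\tau_H(E)=\sup_j\tau_H(A_j)$. In particular, a finite union of compact sets is quasisymmetrically minimal only if one of them is.
\end{prop}
\begin{proof}
It suffices to prove two statements: (a) a compact set $A$ with $\tau_H(A)<t$ is $t$-sparse; (b) if all the sets $A_j$ are $t$-sparse, then $\tau_H(E)\le t$.

(a) Take a sequence $(U_k)$ of order $t'<t$ that captures $A$, and a nest with $U_k\subseteq W_k$. Choose $m$ such that all intervals in $W_{m+1}$ are shorter than $\delta$. Increase $N$ so that $t'(k+m)\le tk$ for $k>N$. The intervals that make up the sets $U_{k+m}$, $k>N$, cover $A$. Take a finite subcover, shrink its members to compact intervals whose interiors still cover $A$, and discard those that miss $A$. Give the label $k$ to the intervals that come from $U_{k+m}$. Downward induction gives $F_k\subseteq W_{k+m}$, so this scheme is as required.

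(b) List the sets $A_j$ so that each occurs infinitely often. We build an increasing sequence of schemes of order $t$. At the $j$th step we add a cover of the $j$th set, using new labels, and we keep all components of $F_1$ shorter than $1$. The first step is possible by the definition of sparseness.

Suppose that the current scheme generates $(F_k)$ and has largest label $N$. Take a scheme for the next set, with labels exceeding $N$ and with a small $\delta$. Let it generate $(F_k')$, and let the union of the two schemes generate $(G_k)$. Write $F[\sigma]$ for the closed $\sigma$-neighbourhood of $F$. Put $\sigma_N=0$ and $\sigma_k=2(\sigma_{k+1}+\delta)$ for $k<N$. We take $\delta$ so small that distinct components of each $F_k$ are more than $2(\sigma_1+\delta)$ apart.

The components of $F_k'$ are disjoint and shorter than $\delta$. So, for $k\le N$, each component of $F_k'\cup F_k[\sigma_k]$ is either a component of $F_k'$, or is contained in $I[\sigma_k+\delta]$ for one component $I$ of $F_k$. For $k\ge2$, its double therefore lies in $F'_{k-1}$ or in $(2I)[\sigma_{k-1}]$. Starting from $G_N=F'_N\cup F_N$, we get by downward induction
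\[G_k\subseteq F_k'\cup F_k[\sigma_k]\qquad(1\le k\le N).\]
Since $\sigma_1\to0$ as $\delta\to0$, the components of $G_1$ are shorter than $1$ when $\delta$ is small enough. This completes the step.

Let $U_k$ be the union of the interiors of all the intervals that receive the label $k$. The sequence $(U_k)$ has order $t$ and captures $E$. Each set $W_1^N$ lies in the set $F_1$ of one of our schemes, and hence in $E[1]$. So the sequence is confined.
\end{proof}

\subsection{Porous sets}
Let $0<\gamma\le1/16$. A set is \emph{$\gamma$-porous} if every bounded open interval $I$ contains an open interval of length $\gamma|I|$ that misses the set. Let $E_\gamma$ be the Cantor set obtained from $[0,1]$ by removing the middle proportion $\gamma$ at every step.

The set $E_\gamma$ is $(\gamma/9)$-porous. Indeed, the condition is clear if $|I|>3$, or if the middle third of $I$ misses $E_\gamma$. Otherwise $I$ contains a construction interval of length at least $|I|/9$, together with its middle gap.

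\begin{prop}\label{prop:porous}
There are absolute constants $c,c'>0$ such that $\tau_P(E)\le c'\log\log(1/\gamma)$ for every bounded $\gamma$-porous set $E$, and $\tau_H(E_\gamma)\ge c\log\log(1/\gamma)$.
\end{prop}
\begin{proof}
For the upper bound, we repeat the construction of Section \ref{sec:main} with different marks. If $J$ is outer, let $z(J)$ be the centre of an open interval of length $\gamma|J|/3$ that lies in the middle third of $J$ and misses $E$. Let $m=\lceil\log(1/\gamma)\rceil+4$. Passing $m$ times to the central child, we reach an interval that contains $z(J)$ and has length $\frac43\,2^{-m}|J|<\gamma|J|/6$. It therefore misses $E$. So $E\cap J$ is covered by $2m$ outer intervals, each of mass at most $\eps\mu(J)$.

Iterating, we cover $g(E)$ by a constant times $(2m)^n$ intervals of length at most $\eps^n$, for every $n$. With $\eps=(2m)^{-2}$ we get $\dim_Pg(E)\le1/2$. As $g$ is $\eps^{-17}$-doubling, Proposition \ref{prop:lower} gives $\tau_P(E)\le34\log(2m)$.

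For the lower bound, put $m=\lfloor\frac12\log(1/\gamma)\rfloor\ge2$ and $r=(1-\gamma)/2>1/4$. Then $r^m>\gamma$. Let $(W_k)$ be a nest, and let $J$ be a construction interval of $E_\gamma$ that is not contained in $W_k$. The doubles of the interiors of its descendants $m$ steps later cover $J$. Hence there is a line of descent $J=J_0\supseteq\dots\supseteq J_m$ with $J_m\not\subseteq W_{k+1}$. For $1\le i\le m$, let $S_i$ be the sibling of $J_i$. The interior of $8S_i$ contains $J_{i-1}\supseteq J_m$, so $S_i\not\subseteq W_{k+4}$ by \eqref{eq:nest}. The intervals $S_1,\dots,S_m$ are pairwise disjoint.

Choose $k_0$ with $[0,1]\not\subseteq W_{k_0}$, and iterate this step. In generation $n$ we obtain $m^n$ disjoint intervals, none of them contained in $W_{k_0+4n}$. Let $\nu$ be the probability measure on $E_\gamma$ that gives each of them mass $m^{-n}$. For $k\ge k_0$, an interval in $W_k$ contains no interval of generation $n=\lfloor(k-k_0)/4\rfloor$. So it meets at most two of them, and its $\nu$-measure is at most $2m^{-n}$.

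If the sets $U_k\subseteq W_k$ form a sequence of order $t<\frac14\log m$, it follows that $\sum_k\nu(U_k)<\infty$. By the Borel--Cantelli lemma, this sequence does not capture $E_\gamma$. Hence $\tau_H(E_\gamma)\ge\frac14\log m$.
\end{proof}

Together with Theorem \ref{thm:main}, this shows that $\Delta_C(E_\gamma)$ is comparable to
\[\frac{\log\log(1/\gamma)}{\log\log(1/\gamma)+\log C}\,,\]
uniformly in $\gamma$ and $C$. Thus, as $\gamma\to0$, the doubling constant needed to bring the dimension of $E_\gamma$ below $1/2$ lies between two fixed positive powers of $\log(1/\gamma)$.

Our estimates determine $\Delta_C(E)$ only up to a bounded factor, which leaves the following question.

\medskip\noindent\textbf{Open problem:} \emph{Let $E\subseteq\R$ be compact, with $\tau_H(E)<\infty$. Does $\Delta_C(E)\log C$, taken for the Hausdorff dimension, converge as $C\to\infty$?}

\end{document}
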